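\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\HD}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[1]{\langle#1\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\BMO}{BMO}
\DeclareMathOperator{\erf}{erf}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1: #2.}}

\title[Optimal Boundary Regularity for SQG]{Optimal boundary regularity for critical SQG on bounded domains}
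\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study critical SQG with the Dirichlet square root of the Laplacian and $L^2$ initial data. On any bounded Lipschitz domain, every weak solution in the energy class becomes $C^{1/3}$ up to the boundary and vanishes there at least as fast as the first eigenfunction. On $C^{1,\beta}$ and $C^{2,\beta}$ domains it becomes as regular as the boundary. On smoother domains its second derivatives become log-Lipschitz, and this is optimal: curvature produces an explicit logarithmic singularity. In particular, every smooth bounded domain carries solutions with $C_c^\infty$ data which are not $C^3$ up to the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Preliminaries}\label{sec:prelim}

The surface quasigeostrophic equation (SQG) governs the surface temperature of a rapidly rotating stratified fluid. It has served as a model for three-dimensional fluid equations since the work of Constantin, Majda and Tabak \cite{CMT}. We study its critically dissipative version on a bounded domain, as formulated by Constantin and Ignatova \cite{CI1,CI2}.

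Let $\Omega\subseteq\R^2$ be bounded, connected and open, with Lipschitz boundary. Let $\eta_0>0,\eta_1,\dots$ be the normalized eigenfunctions of the Dirichlet Laplacian, with eigenvalues $\lambda_0<\lambda_1\le\cdots$, and let $\Lambda=(-\Delta_D)^{1/2}$. The problem is
\begin{equation}\label{eq:sqg}
\begin{cases}
\del_t\theta+u\cdot\grad\theta+\Lambda\theta=0 & (0,\infty)\times\Omega,\\
u=\grad^\perp\psi,\quad \psi=\Lambda^{-1}\theta & (0,\infty)\times\Omega,\\
\theta=\theta_0 & \{0\}\times\Omega.
\end{cases}
\end{equation}
Write $\HD^{1/2}$ for the domain of $\Lambda^{1/2}$ and $\E(f,g)=\pair{\Lambda^{1/2}f,\Lambda^{1/2}g}$ for its inner product.

\begin{definition}
A \textbf{weak solution} of \eqref{eq:sqg} is a function $\theta\in L^\infty(0,\infty;L^2)\cap L^2(0,\infty;\HD^{1/2})$, weakly continuous from $[0,\infty)$ to $L^2(\Omega)$, such that $\theta(0)=\theta_0$ and, in the sense of distributions in $t$,
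\[ \frac{d}{dt}\pair{\theta,\varphi}=\int\theta\,u\cdot\grad\varphi-\E(\theta,\varphi)\qquad\forall\varphi\in C_c^\infty(\Omega). \]
\end{definition}

No energy inequality or suitability condition is assumed. In the three main theorems, $d(x)$ is the distance to $\del\Omega$, the time $S>0$ is arbitrary, and $M=\norm{\theta_0}_{L^2}$. The constant $C$ depends only on $\Omega$, $S$, the exponents in the statement, and an upper bound for $M$.

\begin{theorem}[Lipschitz domains]\label{thm:lip}
For every $\theta_0\in L^2(\Omega)$ there is a weak solution of \eqref{eq:sqg}. Every weak solution satisfies $\norm{\theta(t)}_\infty\le C_1M/t$ with $C_1$ universal. For $t\ge S$ it satisfies
\[ |\theta(t,x)|\le CM\eta_0(x),\qquad \norm{\theta(t)}_{C^{1/3}(\bar\Omega)}\le CM, \]
and $\norm{\theta}_{C^{1/7}([S,\infty)\times\bar\Omega)}\le CM$. If $\eta_0=O(d^\gamma)$ for some $\gamma\in[1/2,1)$, the exponent $1/3$ can be replaced by $\gamma/(2-\gamma)$.
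\end{theorem}

\begin{theorem}[Optimal regularity]\label{thm:reg}
Let $\theta$ be a weak solution, $\beta\in(0,1)$ and $t\ge S$. If $\del\Omega$ is $C^{k,\beta}$ with $k\in\{1,2\}$, then
\[ \norm{\theta(t)}_{C^{k,\beta}(\bar\Omega)}+\norm{\del_t\theta(t)}_{C^{k-1,\beta}(\bar\Omega)}\le CM. \]
If $\del\Omega$ is $C^{3,\beta}$, then for all $x\ne y$ in $\bar\Omega$
\[ |D^2\theta(t,x)-D^2\theta(t,y)|\le CM\,|x-y|\log\Big(2+\frac1{|x-y|}\Big). \]
\end{theorem}

For the third theorem, let $n$ be the inward normal, $s$ the arclength with $\Omega$ on the left, and $\kappa$ the curvature ($\kappa=1$ for the unit disc). Let $\bar x$ be the boundary point nearest to $x$. On $\del\Omega$ define
\[ \W:=\kappa\,\big(\del_n\psi\;\del_s\del_n\theta-\del_n\theta\;\del_s\del_n\psi\big). \]

\begin{theorem}[The boundary singularity]\label{thm:sing}
Let $\del\Omega$ be $C^{3,\beta}$. For every weak solution and every $t>0$, uniformly as $d=d(x)\to0$,
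\begin{equation}\label{eq:expansion}
\Delta\theta(t,x)=\frac8\pi\,\W(t,\bar x)\,d\log\frac1d+o\Big(d\log\frac1d\Big).
\end{equation}
Given $0<S<T$, there is a nonempty open set of data in $L^2(\Omega)$ for which every weak solution has $\W(t,\cdot)\not\equiv0$ at every $t\in[S,T]$. This set contains arbitrarily small $C_c^\infty(\Omega)$ functions. At these times $\theta(t)$ is not in $C^{2,1}(\bar\Omega)$, nor in $H^m(\Omega)$ for any $m>7/2$.
\end{theorem}

Theorem~\ref{thm:sing} shows that the logarithm in Theorem~\ref{thm:reg} is necessary on every domain, however smooth. The exact solution $e^{-t\sqrt{\lambda_0}}\eta_0$ shows that the rate of vanishing in Theorem~\ref{thm:lip} is sharp. It also shows that the exponent $k+\beta$ is sharp, since by Hopf's lemma and the implicit function theorem $\eta_0$ is no smoother than $\del\Omega$. We do not determine the best exponent valid on all Lipschitz domains; reentrant corners show that it lies between $1/3$ and $1/2$. We also make no claim of uniqueness for $L^2$ data.

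\vskip.3cm
Without boundaries, global regularity is due to Caffarelli and Vasseur \cite{CV} and to Kiselev, Nazarov and Volberg \cite{KNV}. On bounded domains, Constantin and Ignatova constructed weak solutions \cite{CI1} and proved interior estimates \cite{CI2}. They raised the questions of $C^\alpha$ and of $C^\infty$ regularity up to the boundary, and in \cite{CI3} they tied boundary regularity to bounds on $\theta/\eta_0$. Stokols and Vasseur \cite{SV} settled the first question. On $C^{2,\beta}$ domains they constructed, for any $L^2$ datum, a solution which is H\"older continuous up to the boundary, with a small exponent depending on $S$ and on the size of the datum. Iwabuchi treated the ball \cite{Iw1} and the half-plane \cite{Iw2} in Besov spaces. The strongest earlier result we know is that of Constantin, Ignatova and Nguyen \cite{CIN}. On smooth domains and for H\"older data, they prove global existence and uniqueness, by means of a priori bounds in $L^\infty_tC^\alpha\cap L^1_tC^{1+\alpha/2}$.

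Theorems~\ref{thm:lip} and \ref{thm:reg} extend these results to Lipschitz domains and to all weak solutions, and give the optimal exponents on $C^{k,\beta}$ domains. Theorem~\ref{thm:sing} answers the $C^\infty$ question in the negative. We point out that Theorem~1 of the arXiv version of \cite{CIN} asserts the propagation of $H_0^1\cap H^m$ regularity for every $m>5/2$. By Theorem~\ref{thm:sing} this cannot hold for $m>7/2$. The reason is that $\Delta(u\cdot\grad\theta)$ need not vanish on a curved boundary. There is no conflict with the H\"older estimates of \cite{CIN}, or with the half-plane, where $\kappa=0$.

\vskip.3cm
The difficulty on a Lipschitz domain is that $u$ can blow up like a power of $d$, which is supercritical. Our main observation is that the large part of $u$ runs along the level curves of a positive harmonic function $w$ vanishing on $\del\Omega$. The component of $u$ across these curves obeys scale-invariant bounds (Section~\ref{sec:velocity}). We prove this with a conformal map, a tool used in a related way for the Euler equation by Lacave and Zlato\v s \cite{LZ}. It lets us justify the chain rule up to the boundary for any weak solution. It also lets us estimate $\theta/\phi(w)$ in $L^p$ for concave $\phi$. Weighted estimates of this kind appear in \cite{CI3}, and the algebra behind ours is the ground state representation (see \cite{FS}). In the interior we use the linear estimates of \cite{CV} and of Silvestre \cite{Si}, in a frame that moves with the fluid, as in \cite{CV,SV}.

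For higher regularity we use Besov spaces adapted to $\Delta_D$, as do \cite{IMT,SV,Iw1}, but we define them through the heat semigroup. Rellich's identity gives an exact formula for the commutator of this semigroup with $u\cdot\grad$. Each Littlewood--Paley block is then damped by a linear variant of the nonlinear maximum principle of Constantin and Vicol \cite{CoVi}. The same formula identifies the coefficient $\W$.

\vskip.3cm
Section~\ref{sec:lambda} collects properties of $\Lambda$, and Section~\ref{sec:velocity} estimates the velocity. Section~\ref{sec:weak} constructs weak solutions and shows that all of them are bounded. Theorem~\ref{thm:lip} is proved in Section~\ref{sec:holder}. Section~\ref{sec:LP} develops the Littlewood--Paley theory, which yields Theorem~\ref{thm:reg} in Section~\ref{sec:reg} and Theorem~\ref{thm:sing} in Section~\ref{sec:sing}. Three technical lemmas are deferred to Appendix~\ref{sec:tech}.

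\vskip.3cm
\textbf{Notation.} We write $\grad^\perp=(-\del_2,\del_1)$ and $\norm f_{1/2}^2=\E(f,f)$. The H\"older seminorm of order $\sigma$ is $[\,\cdot\,]_\sigma$, and $E$ is extension by zero to $\R^2$. On $\R^2$ we put $|D|=(-\Delta)^{1/2}$ and $R^\perp=\grad^\perp|D|^{-1}$. A \emph{Whitney ball} is a ball $B(x,d(x)/4)$. The relation $a\lesssim b$ means $a\le Cb$, and the constants $c,C>0$ may change from line to line. Since $S$ is arbitrary, a bound proved for $t\ge S$ may afterwards be used for $t\ge S/2$.

\section{Properties of the Fractional Dirichlet Laplacian}\label{sec:lambda}

This section records what we need about $\Lambda$ on a Lipschitz domain. Let $P_\tau=e^{\tau\Delta_D}$, with kernel $H_\tau\ge0$. The Gaussian bounds for $H_\tau$ and its time derivatives \cite[Chapter 6]{Ou}, together with $\lambda_0>0$, give for each $j\ge0$
\begin{equation}\label{eq:gauss}
|(\tau\Delta)^jH_\tau(x,y)|\lesssim g_\tau(x-y),\qquad g_\tau(z):=\tau^{-1}e^{-c\tau-c|z|^2/\tau}.
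\end{equation}
By the exterior cone condition there is $\varpi<1$ such that
\begin{equation}\label{eq:kill}
P_\tau1(x)\le\varpi\qquad\text{whenever }\tau\ge d(x)^2.
\end{equation}
With $c_*=1/(2\sqrt\pi)$, we have the subordination formulas
\begin{equation}\label{eq:subord}
\Lambda f=c_*\int_0^\infty(f-P_\tau f)\,\frac{d\tau}{\tau^{3/2}},\qquad \Lambda^{-1}f=\frac1{\sqrt\pi}\int_0^\infty P_\tau f\,\frac{d\tau}{\tau^{1/2}}.
\end{equation}
Put $K(x,y)=c_*\int_0^\infty H_\tau(x,y)\tau^{-3/2}\,d\tau$. The interior lower bound for the heat kernel gives $K(x,y)\ge c|x-y|^{-3}$ when $x$ and $y$ lie in one Whitney ball.

\begin{lemma}\label{lem:sobolev}
Let $f\in\HD^{1/2}$.
\begin{enumerate}[(a)]
\item $\norm{|D|^{1/2}Ef}_2\le\norm f_{1/2}$ and $\norm{f/\sqrt d}_2\lesssim\norm f_{1/2}$. For functions supported in a fixed compact subset of $\Omega$, the norms of $\HD^{1/2}$ and $H^{1/2}(\R^2)$ are equivalent.
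\item $\norm{\zeta f}_{1/2}\lesssim(\norm\zeta_\infty+\norm{d\grad\zeta}_\infty)\norm f_{1/2}$.
\item If $\phi$ is $1$-Lipschitz with $\phi(0)=0$, then $\norm{\phi(f)}_{1/2}\le\norm f_{1/2}$. If $\phi$ is also nondecreasing, then $\norm{\phi(f)}_{1/2}^2\le\E(f,\phi(f))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), interpolate between $L^2$ and $H_0^1$, using Hardy's inequality $\norm{f/d}_2\lesssim\norm{\grad f}_2$. Part (c) follows from \eqref{eq:subord} and the identity
\[ \pair{f-P_\tau f,g}=\frac12\iint[f(x)-f(y)][g(x)-g(y)]H_\tau(x,y)+\int fg\,(1-P_\tau1).\qedhere \]
\end{proof}

\begin{lemma}\label{lem:holderheat}
If $Ef\in C^\sigma(\R^2)$ with $0<\sigma<1$, then for each $j\ge1$
\[ \norm{f-P_\tau f}_\infty+\norm{(\tau\Delta)^jP_\tau f}_\infty\lesssim\tau^{\sigma/2}[Ef]_\sigma. \]
\end{lemma}

\begin{proof}
Let $f_1\in C_c^\infty(\Omega)$ be the mollification of $f\mathbf 1_{\{d>2\sqrt\tau\}}$ at scale $\sqrt\tau$. Then $\norm{f-f_1}_\infty+\tau\norm{\Delta f_1}_\infty\lesssim\tau^{\sigma/2}[Ef]_\sigma$. Apply \eqref{eq:gauss} to $f-f_1$ and to $\Delta f_1$.
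\end{proof}

In the interior, $\Lambda$ differs from $|D|$ by a smooth term.

\begin{lemma}\label{lem:compare}
Let $f\in L^2(\Omega)$, and let $\tilde f\in L^2(\R^2)$ have compact support and agree with $f$ on a ball $B\subseteq\Omega$. Then
\[ \A(x,z):=e^{-|z|\Lambda}\Lambda^{-1}f-e^{-|z||D|}|D|^{-1}\tilde f \]
is harmonic in $B\times\R$, and in $B$
\[ \grad^\perp\Lambda^{-1}f=R^\perp\tilde f+\grad^\perp\A(\cdot,0),\qquad \Lambda f=|D|\tilde f+\del_z^2\A(\cdot,0). \]
\end{lemma}

\begin{proof}
The function $\A$ is harmonic for $z>0$, and it is $C^1$ in $z\ge0$ with values in $L^2(B)$. Since $\del_z\A(\cdot,0^+)=\tilde f-f=0$ on $B$, its even reflection is harmonic. The formulas follow by differentiation.
\end{proof}

Taking $\tilde f=Ef$, we see that the velocity of a weak solution lies in $L^2(0,\infty;H^{1/2}_{\rm loc}(\Omega))$.

\section{The Velocity Near a Lipschitz Boundary}\label{sec:velocity}

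Fix a function $w\in H_0^1(\Omega)$ with $0<w\le1$ such that $-\Delta w$ is nonnegative and belongs to $C_c^\infty(\Omega)$. Then $P_\tau w\le w$, and $w\lesssim\eta_0$ by the maximum principle. Near $\del\Omega$ the function $w$ is harmonic. Hence $|\grad w|\lesssim w/d$, and $w$ is comparable to a constant on each Whitney ball. Define
\[ Zf:=\frac dw\,\grad^\perp w\cdot\grad f. \]
Thus $|Zf|\lesssim|\grad f|$, and $Z$ differentiates along the level curves of $w$. The goal of this section is to bound
\begin{equation}\label{eq:defb}
b:=|Z\psi|=\frac dw\,|u\cdot\grad w|.
\end{equation}

\begin{proposition}\label{prop:b}
There is $\delta=\delta(\Omega)\in(0,1)$ such that the following hold for any function $\theta\in L^2(\Omega)$, with $\psi=\Lambda^{-1}\theta$.
\begin{enumerate}[(a)]
\item $\int_{\{\rho<d\le2\rho\}}b^2\lesssim\rho\,\norm\theta_{1/2}^2$ for every $\rho>0$.
\item $\int_Bb^4\lesssim|B|\,\norm\theta_\infty^4$ for every Whitney ball $B$.
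\item $b\lesssim d^\sigma[E\theta]_\sigma$ for $0<\sigma<\delta$.
\end{enumerate}
\end{proposition}

We work in conformal coordinates. Near a boundary point $x_0$, after a rotation, $\Omega$ coincides with the region $\Omega'$ above a Lipschitz graph. Let $\Phi$ map the upper half-plane $\Hp$ conformally onto $\Omega'$, fixing $\infty$. It extends to a homeomorphism of the closures, and $|\arg\Phi'|<\mu\pi/2$ for some $\mu<1$ \cite{Ke}. Finitely many such charts cover $\del\Omega$, so we may use a single $\mu$.

Let $x=\Phi(z)$ be close to $x_0$, with $z=z_1+iz_2$. Koebe's theorem, and Schwarz reflection of the positive harmonic function $\tilde w=w\circ\Phi$, give
\begin{equation}\label{eq:koebe}
d(x)\approx z_2|\Phi'(z)|,\qquad \tilde w\approx z_2,\qquad|\del_1\tilde w|\lesssim z_2,\qquad|\del_2\tilde w|\lesssim1.
\end{equation}
By Lemma~\ref{lem:conformal}, $z_2^{1+\mu}\lesssim d\lesssim z_2^{1-\mu}$. So for some $N=N(\Omega)\ge1$
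\begin{equation}\label{eq:wsize}
d^N\lesssim w\lesssim d^{1/2}\qquad\text{in }\Omega.
\end{equation}

\begin{lemma}\label{lem:elliptic}
There is $p>2$ such that $|Zf|\lesssim d^{1-2/p}\norm{\Delta f}_p$ for all $f\in H_0^1(\Omega)$ with $\Delta f\in L^p$.
\end{lemma}

\begin{proof}
Choose $p\in(2,4]$ whose conjugate exponent $q$ exceeds $1+\mu$. Away from $\del\Omega$ the claim is the interior $W^{2,p}$ estimate. Near $x_0$, let $\chi$ be a cutoff supported in the chart and equal to $1$ near $x_0$. Put $f_1=-\Delta(\chi f)$. On a planar Lipschitz domain $\norm f_{W^{1,p}}\lesssim\norm{\Delta f}_p$ for these $p$ \cite[Theorem 0.5]{JK}, so $\norm{f_1}_p\lesssim\norm{\Delta f}_p$.

The function $\tilde f=(\chi f)\circ\Phi$ is given by
\[ \tilde f(z)=\int_\Hp\mathcal G(z,\zeta)f_1(\Phi(\zeta))|\Phi'(\zeta)|^2\,d\zeta,\qquad\mathcal G(z,\zeta)=\frac1{2\pi}\log\frac{|z-\bar\zeta|}{|z-\zeta|}, \]
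where $\zeta$ ranges over a bounded set. For $z$ and $\zeta$ in a bounded set,
\[ |\del_{z_1}\mathcal G|+z_2|\del_{z_2}\mathcal G|\lesssim\frac{z_2\zeta_2}{|z-\zeta||z-\bar\zeta|^2}+\frac{z_2}{|z-\zeta|}\lesssim\frac{z_2}{|z-\zeta||z-\bar\zeta|}. \]
We have $(\grad^\perp w\cdot\grad f)(x)=|\Phi'(z)|^{-2}(\grad^\perp\tilde w\cdot\grad\tilde f)(z)$. So by \eqref{eq:koebe} and H\"older's inequality,
\[ |Zf(x)|\lesssim\frac{|\del_1\tilde f|+z_2|\del_2\tilde f|}{|\Phi'(z)|}\lesssim\frac{\norm{f_1}_p}{|\Phi'(z)|}\left(\int_\Hp\frac{z_2^q\,|\Phi'(\zeta)|^2}{|z-\zeta|^q|z-\bar\zeta|^q}\,d\zeta\right)^{1/q}. \]
On $|\zeta-z|<z_2/2$ we have $|\Phi'(\zeta)|\approx|\Phi'(z)|$, and this disc contributes $O(d^2z_2^{-q})$ to the integral. By Lemma~\ref{lem:conformal}, the region $|\zeta-z|\approx2^jz_2$ with $j\ge0$ contributes $O(d^2z_2^{-q}2^{2j(1+\mu-q)})$. These terms are summable because $q>1+\mu$. Therefore $|Zf(x)|\lesssim d^{2/q-1}\norm{f_1}_p$, and $2/q-1=1-2/p$.
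\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:b}]
We first show that for some $\delta\in(0,1)$
\begin{equation}\label{eq:ZH}
|Z_xH_\tau(x,y)|\lesssim\min\big(1,d(x)/\sqrt\tau\big)^\delta\,\tau^{-1/2}g_\tau(x-y).
\end{equation}
The interior gradient estimate for $\Delta$ and \eqref{eq:gauss} give $|\grad_xH_\tau|\lesssim g_\tau/\min(d,\sqrt\tau)$. This settles the case $d\ge\sqrt\tau$. Lemma~\ref{lem:elliptic} and \eqref{eq:gauss} give $|Z_xH_\tau|\lesssim(d/\sqrt\tau)^{1-2/p}\tau^{-3/2}$. For $d<\sqrt\tau$, take a geometric mean of the two bounds with a small weight on the first. This proves \eqref{eq:ZH}, with a smaller $c$ in $g_\tau$.

\textbf{Proof of (a).} We have $\psi=2\int_0^\infty P_\tau(\Lambda P_\tau\theta)\,d\tau$ and $\norm{\Lambda P_\tau\theta}_2\lesssim\tau^{-1/4}\norm\theta_{1/2}$. The layer $\{\rho<d\le2\rho\}$ meets a ball of radius $r\ge\rho$ in measure $O(\rho r)$. By \eqref{eq:ZH} and Schur's test, $ZP_\tau$ maps $L^2(\Omega)$ to $L^2$ of the layer with norm $\lesssim\tau^{-1/2}\min(1,\rho/\sqrt\tau)^{\delta+1/2}$. It remains to note that
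\[ \int_0^\infty\tau^{-3/4}\min(1,\rho/\sqrt\tau)^{\delta+1/2}\,d\tau\lesssim\rho^{1/2}. \]

\textbf{Proof of (b).} Let $\rho$ be the radius of $B$, and use \eqref{eq:subord} for $\psi$. By \eqref{eq:ZH}, the range $\tau>\rho^2$ contributes $O(\norm\theta_\infty)$ to $Z\psi$ on $B$. For $\tau\le\rho^2$, the function $P_\tau\theta-e^{\tau\Delta_{\R^2}}(\theta\mathbf 1_{2B})$ is caloric in $2B$, vanishes there initially, and is bounded by $2\norm\theta_\infty$. Its gradient on $B$ is therefore $O(\norm\theta_\infty/\rho)$, which also contributes $O(\norm\theta_\infty)$. Finally, $\int_0^{\rho^2}\tau^{-1/2}\grad e^{\tau\Delta_{\R^2}}\,d\tau$ is bounded on $L^4(\R^2)$ uniformly in $\rho$, by Mikhlin's theorem.

\textbf{Proof of (c).} Normalize $[E\theta]_\sigma=1$. For $\tau\le d(x)^2$, Lemma~\ref{lem:holderheat} and the interior gradient estimate for $P_\tau\theta-\theta(x)$ give $|\grad P_\tau\theta(x)|\lesssim\tau^{(\sigma-1)/2}$. For $\tau>d(x)^2$, we have $|\theta(y)|\le(\sqrt\tau+|x-y|)^\sigma$, so \eqref{eq:ZH} gives $|ZP_\tau\theta(x)|\lesssim(d/\sqrt\tau)^\delta\tau^{(\sigma-1)/2}$. Integrate against $\tau^{-1/2}d\tau$.
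\end{proof}

\section{Existence and Boundedness of Weak Solutions}\label{sec:weak}

\begin{proposition}\label{prop:exist}
For every $\theta_0\in L^2(\Omega)$ a weak solution exists. Every weak solution satisfies
\[ \norm{\theta(t)}_2\le M,\qquad\norm{\theta(t)}_\infty\le C_1M/t. \]
\end{proposition}

The bounds come from a chain rule. In the interior we prove it with the commutator of DiPerna and Lions \cite{DL}; for critical SQG on the torus this is noted in \cite[Remark 2.2]{Yu}. Proposition~\ref{prop:b} shows that there is no flux through the boundary.

\begin{lemma}[Chain rule]\label{lem:chain}
Let $\theta$ be a weak solution. Let $G\in C^1(\R)$ satisfy $G(0)=G'(0)=0$, with $G'$ bounded and Lipschitz. Let $W$ be a $C^1([0,1])$ function of $w$. Then for all $0\le t_1<t_2$
\begin{equation}\label{eq:chain}
\int G(\theta)W\,\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\E(\theta,G'(\theta)W)\,dt=\int_{t_1}^{t_2}\!\!\int G(\theta)\,u\cdot\grad W.
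\end{equation}
\end{lemma}

\begin{proof}
\step{1}{Compactly supported weights}
We first prove \eqref{eq:chain} with $\varphi\in C_c^1(\Omega)$ in place of $W$. Let a subscript $\eps$ denote convolution in $x$ with an even mollifier $\zeta_\eps$. Near the support of $\varphi$ we have $\del_t\theta_\eps+u\cdot\grad\theta_\eps+(\Lambda\theta)_\eps=r_\eps$. Because $\div u=0$,
\begin{equation}\label{eq:DL}
r_\eps(x)=-\int[\theta(x-y)-\theta(x)]\,[u(x-y)-u(x)]\cdot\grad\zeta_\eps(y)\,dy.
\end{equation}
Both $\theta$ and $u$ lie in $L^2_tH^{1/2}_{\rm loc}$, so each difference is $o(\eps^{1/2})$ in $L^2_tL^2_{\rm loc}$. Hence $r_\eps\to0$ in $L^1_tL^1_{\rm loc}$.

Multiply the equation by the bounded function $G'(\theta_\eps)\varphi$ and integrate. The dissipation term is $\E(\theta,(G'(\theta_\eps)\varphi)_\eps)$. Its second argument is bounded in $L^2_t\HD^{1/2}$ and converges in $L^2_{t,x}$, so it converges weakly in $L^2_t\HD^{1/2}$. The other terms converge because $\theta_\eps(t)\to\theta(t)$ in $L^2_{\rm loc}$ for every $t$.

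\step{2}{Removing the cutoff}
Take $\varphi=W\chi_L$ with $\chi_L=\chi(L^{-1}\log(1/w))$, where $\chi$ is smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. As $L\to\infty$, Lemma~\ref{lem:sobolev} gives $G'(\theta)W\chi_L\to G'(\theta)W$ weakly in $L^2_t\HD^{1/2}$. By \eqref{eq:wsize} we have $|G(\theta)u\cdot\grad W|\lesssim|\theta||u|/\sqrt d$, which is integrable.

It remains to control the term containing $\grad\chi_L$. By \eqref{eq:defb}, $|u\cdot\grad\chi_L|\lesssim b/(Ld)$. By \eqref{eq:wsize}, the support of $\chi_L$ is covered by $O(L)$ layers $\{\rho<d\le2\rho\}$. So Proposition~\ref{prop:b}(a) gives
\[ \int|G(\theta)W\,u\cdot\grad\chi_L|\lesssim L^{-1}\norm{\theta/\sqrt d}_2\,L^{1/2}\norm\theta_{1/2}\lesssim L^{-1/2}\norm\theta_{1/2}^2. \]
This tends to zero in $L^1_t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Take increasing finite-dimensional spaces $V_j\subseteq C_c^\infty(\Omega)$ such that each test function is a $C^1$ limit of elements of $\bigcup V_j$ with supports in a common compact set. Solve the weak formulation for $\theta_j(t)\in V_j$, with test functions in $V_j$ and with the $L^2$ projection of $\theta_0$ as datum. Testing with $\theta_j$ bounds it in $L^\infty L^2\cap L^2\HD^{1/2}$. For fixed $\varphi\in\bigcup V_j$, the functions $\pair{\theta_j,\varphi}$ are equi-Lipschitz in $t$. So a subsequence converges weakly in $L^2$, locally uniformly in $t$. Since $\HD^{1/2}$ embeds compactly in $L^2$, it converges strongly in $L^2([0,T]\times\Omega)$ for each $T$. The velocities then converge strongly too, and the limit is a weak solution.

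Now let $\theta$ be any weak solution and $\lambda\ge0$. Apply Lemma~\ref{lem:chain} with $W=1$ and $G'(y)=\min((y-\lambda)_+,j)$. Use Lemma~\ref{lem:sobolev}(c),(a) and let $j\to\infty$. For $\theta_\lambda=(E\theta-\lambda)_+$ we obtain
\[ \norm{\theta_\lambda(t_2)}_2^2+2\int_{t_1}^{t_2}\norm{|D|^{1/2}\theta_\lambda}_2^2\,dt\le\norm{\theta_\lambda(t_1)}_2^2, \]
and likewise for $-\theta$. The case $\lambda=0$ gives the $L^2$ bound. By \cite[Theorem 1]{CV}, a function on $\R^2$ which satisfies these inequalities is bounded by $C_1M/t$.
\end{proof}

For $t\ge S$ we now have $\theta u\in L^2$. So the equation holds in $H^{-1}(\Omega)$, and
\begin{equation}\label{eq:dt}
\norm{\del_t\theta}_{H^{-1}}\lesssim M.
\end{equation}

\section{H\"older Continuity}\label{sec:holder}

Here we prove Theorem~\ref{thm:lip}. We combine an interior estimate with a weighted $L^p$ inequality, and use each of them twice. The first round gives a small H\"older exponent, and the second gives the stated bounds. Throughout, $\theta$ is a nonzero weak solution.

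\begin{lemma}[Interior estimate]\label{lem:interior}
Let $\gamma\in[0,1)$, and suppose that $|e^{-z\Lambda}\theta|+|e^{-z\Lambda}\psi|\lesssim Md^\gamma$ for all $z\ge0$ and $t\ge S/2$. Then there is $\alpha\in(0,1)$ such that for $t\ge S$
\[ |\theta(t,x)-\theta(t,y)|\lesssim Md(x)^\gamma\left(\frac{|x-y|}{d(x)^{2-\gamma}}\right)^\alpha\qquad\text{if }|x-y|\le c\,d(x)^{2-\gamma}. \]
If also $\norm{E\theta(t)}_{C^\sigma}\lesssim M$ for $t\ge S/2$ and some $\sigma\in(0,1)$, then any $\alpha<1$ may be taken.
\end{lemma}

\begin{proof}
Fix $(t_0,x_0)$ with $t_0\ge S$, and let $B$ be the Whitney ball at $x_0$, of radius $\rho$. Let $\tilde\theta$ be $\theta$ times a standard cutoff which equals $1$ on $2B$ and is supported in $3B$. The harmonic function of Lemma~\ref{lem:compare} satisfies $|\A|+|\del_z\A|\lesssim M\rho^\gamma$ on $2B\times\R$. Hence on $B\times\{0\}$
\[ |\grad\A|+|\del_z^2\A|\lesssim M\rho^{\gamma-1},\qquad|D_x^2\A|\lesssim M\rho^{\gamma-2}. \]

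Let $r=c_1\rho^{2-\gamma}$, with $c_1$ small enough that $r\le\min(S/2,\rho/8)$. Let $\zeta_r$ be a mollifier of radius $r$, and solve
\[ \dot\xi=(\zeta_r*u)(t,\xi),\qquad\xi(t_0)=x_0. \]
Since $\norm{R^\perp\tilde\theta}_4\lesssim\rho^{1/2}$, we have $|\dot\xi|\lesssim\rho^{\gamma-1}+(\rho/r)^{1/2}$. In time $r$ the path moves a distance $O(c_1^{1/2}\rho)$, so for small $c_1$ it stays in $\frac12B$.

For $s\in[-1,0]$ put $t=t_0+rs$ and
\[ \Theta(s,y)=\tilde\theta(t,\xi(t)+ry),\qquad V(s,y)=u(t,\xi(t)+ry)-\dot\xi(t). \]
In the unit ball $B_1$ we have $\del_s\Theta+\div(V\Theta)+|D|\Theta=f$, where $f$ is the rescaling of $-r\del_z^2\A$. Thus $\norm\Theta_\infty+\norm f_\infty\lesssim M\rho^\gamma$.

On $B_2$, the field $V$ is the sum of $R^\perp\Theta$ and the rescaling of $\grad^\perp\A$, each with its $\zeta_1$-average subtracted. The second field has Lipschitz norm $\lesssim r\rho^{\gamma-2}\lesssim1$. We cut off its stream function outside $B_1$. This extends $V|_{B_1}$ to a divergence-free field on $\R^2$ with $\norm V_{\BMO}+\norm V_{L^1(B_1)}\lesssim1$.

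Under the additional hypothesis we have $|\theta|\lesssim\rho^\sigma$ on $3B$. So $[\tilde\theta]_\sigma\lesssim1$, and hence $[V]_\sigma\lesssim1$. In both cases Lemma~\ref{lem:plane} applies, and we scale back.
\end{proof}

\begin{lemma}[Weighted inequality]\label{lem:weighted}
Let $\phi$ be concave and increasing on $[0,\infty)$ and $C^1$ on $(0,\infty)$, with $\phi(0)=0$. For $\eps\in(0,1)$ and $p\ge4$ put
\[ w_\eps=w+\eps,\qquad h=\phi(w_\eps),\qquad v=\theta/h,\qquad I(t)=\int|v|^ph^2, \]
\[ \mathcal D(t)=\iint\big(|v(x)|^{p/2}-|v(y)|^{p/2}\big)^2h(x)h(y)K(x,y). \]
Then $I$ is locally absolutely continuous for $t>0$, and
\begin{equation}\label{eq:weighted}
I'+\mathcal D+2c_*p\int\frac{|v|^ph^2}d\left(1-\frac{\varpi\phi(w_\eps/\varpi)}{\phi(w_\eps)}\right)\le(p-2)\int\frac{|v|^ph^2}d\;\frac{w_\eps\phi'(w_\eps)}{\phi(w_\eps)}\,b.
\end{equation}
\end{lemma}

\begin{proof}
Since $\theta$ is bounded for positive times, we may use Lemma~\ref{lem:chain} with $G(\theta)=|\theta|^p$ and $W=h^{2-p}$. By \eqref{eq:defb}, the transport term is at most the right side of \eqref{eq:weighted}.

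Write $v^*=|v|^{p-2}v$. The dissipation term is $p\,\E(hv,hv^*)$. For each $\tau$,
\[ \pair{hv-P_\tau(hv),hv^*}=\frac12\iint[v(x)-v(y)][v^*(x)-v^*(y)]\,h(x)h(y)H_\tau(x,y)+\int|v|^ph\,(h-P_\tau h). \]
We have the elementary inequality
\[ \frac p2\,[v(x)-v(y)][v^*(x)-v^*(y)]\ge\big(|v(x)|^{p/2}-|v(y)|^{p/2}\big)^2, \]
so the double integral accounts for $\mathcal D$.

Let $\ell=P_\tau1(x)$. Jensen's inequality and $P_\tau w_\eps\le w_\eps$ give $P_\tau h\le\ell\phi(w_\eps/\ell)$ at $x$. By concavity, the right side is nondecreasing in $\ell$. Hence $P_\tau h\le h$ for all $\tau$. By \eqref{eq:kill}, also $P_\tau h\le\varpi\phi(w_\eps/\varpi)$ for $\tau\ge d(x)^2$. Integrating against $c_*\tau^{-3/2}d\tau$ gives the third term in \eqref{eq:weighted}.
\end{proof}

\begin{proposition}\label{prop:first}
There is $\sigma>0$, depending on the same quantities as $C$, such that $\norm{E\theta(t)}_{C^\sigma(\R^2)}\lesssim M$ for $t\ge S$.
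\end{proposition}

\begin{proof}
\step{1}{A differential inequality}
Take $\phi(y)=y^a$ with $a=10/(p-2)$ and $p\ge22$. Then $I=\int|\theta|^pw_\eps^{-10}$. Put $g=|v|^{p/2}$ and $J=\int g^2h^2/d$. Since $a\le1/2$, inequality \eqref{eq:weighted} gives, for any $L>0$,
\[ I'+\mathcal D+cpJ\le10\int\frac{g^2h^2}d\,b\le10LJ+\frac{10}L\int\frac{g^2h^2}d\,b^2. \]
Here and in the next display the constants do not depend on $p$, $L$ or $\eps$.

On a Whitney ball $B$ of radius $\rho$, the function $h$ is comparable to a constant $h_B$. Proposition~\ref{prop:b}(b) and the Sobolev inequality on $B$ give, for $t\ge S/2$,
\[ \int_B\frac{g^2h^2}d\,b^2\lesssim h_B^2\norm g_{L^4(B)}^2\lesssim h_B^2\left(\iint_{B\times B}\frac{|g(x)-g(y)|^2}{|x-y|^3}+\frac1\rho\int_Bg^2\right). \]
Summing over a Whitney cover with bounded overlap yields $\int g^2h^2b^2/d\lesssim\mathcal D+J$. Now fix $L$ large, and then $p$ large. We obtain $I'+J\le0$.

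\step{2}{An integral bound}
Let $t_1\ge S/2$, $s=t-t_1\in(0,S/2]$ and $m=10N+1$. Split $\Omega$ at $d=s/m$ and use \eqref{eq:wsize}. This gives $I\le(s/m)J+CM^ps^{-10N}$, and hence $(s^mI)'\le CM^p$. Integrate up to $s=S/2$ and let $\eps\to0$. Since $w\lesssim d^{1/2}$,
\begin{equation}\label{eq:intdecay}
\int|\theta(t)|^pd^{-5}\lesssim M^p\qquad\text{for }t\ge S.
\end{equation}

\step{3}{A pointwise bound}
By Proposition~\ref{prop:exist} and \eqref{eq:subord}, Lemma~\ref{lem:interior} applies with $\gamma=0$ and some $\alpha>0$. Let $\ell=|\theta(t,x)|/M$. Then $|\theta(t)|\ge\ell M/2$ on a ball about $x$ of radius $c\,\ell^{1/\alpha}d(x)^2$. So \eqref{eq:intdecay} gives $\ell^{p+2/\alpha}\lesssim d(x)$.

If $|x-y|\le c\,d(x)^3$, Lemma~\ref{lem:interior} bounds $|\theta(t,x)-\theta(t,y)|$ by $CM|x-y|^{\alpha/3}$. Otherwise $d(x)+d(y)\lesssim|x-y|^{1/3}$, and we apply the bound on $\ell$ at both points.
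\end{proof}

\begin{proposition}\label{prop:second}
For $t\ge S$ we have $|\theta|\lesssim Mw$.
\end{proposition}

\begin{proof}
We may assume $\sigma<\delta$ in Proposition~\ref{prop:first}. Then $b\lesssim d^\sigma$ for $t\ge S/2$, by Proposition~\ref{prop:b}(c). Take
\[ \phi(y)=\frac y{1+y^a},\qquad a=\frac\sigma{2N}. \]
This function is concave and increasing, and $h\approx w_\eps$. Also $y\phi'(y)\le\phi(y)$, and
\[ 1-\frac{\varpi\phi(w_\eps/\varpi)}{\phi(w_\eps)}=\frac{(\varpi^{-a}-1)w_\eps^a}{1+\varpi^{-a}w_\eps^a}\ge c\,d^{\sigma/2}. \]
So \eqref{eq:weighted} gives, with constants independent of $p$ and $\eps$,
\[ I'\le p\int|v|^ph^2\big(Cd^{\sigma-1}-c\,d^{\sigma/2-1}\big)\le p\int|v|^ph^2\big(C-d^{-1/2}\big). \]
Let $t_1\ge S/2$, $s=t-t_1\le\min(1,S/2)$ and $m=2Np+1$. Then
\[ (s^mI)'\le p\,s^{m-1}\int|v|^ph^2\big(3N+C-s\,d^{-1/2}\big). \]
The integrand is positive only where $d\ge cs^2$, and there $|v|\le CMs^{-2N}$. Hence $(s^mI)'\le p(CM)^p$. Integrate, take $p$-th roots, and let $p\to\infty$ and then $\eps\to0$.
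\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Existence and the $L^\infty$ bound are in Proposition~\ref{prop:exist}. Proposition~\ref{prop:second} and $w\lesssim\eta_0$ give $|\theta|\lesssim M\eta_0$. Applied to the solution $e^{-t\sqrt{\lambda_0}}\eta_0$, the same proposition gives $\eta_0\lesssim w\lesssim d^{1/2}$. So the hypothesis $\eta_0=O(d^\gamma)$ always holds with $\gamma=1/2$.

The operators $e^{-z\Lambda}$ and $\Lambda^{-1}$ preserve positivity and have $\eta_0$ as an eigenfunction. Therefore Lemma~\ref{lem:interior} applies with this $\gamma$, and by Proposition~\ref{prop:first} we may take $\alpha=\gamma/(2-\gamma)$. This gives $|\theta(t,x)-\theta(t,y)|\lesssim M|x-y|^\alpha$ when $|x-y|\le c\,d(x)^{2-\gamma}$. For the remaining pairs,
\[ |\theta(t,x)|+|\theta(t,y)|\lesssim M(d(x)+|x-y|)^\gamma\lesssim M|x-y|^\alpha. \]

Finally, let $t,t'\ge S$ and $r>0$. If $d(x)>r$, mollify at scale $r$ and use \eqref{eq:dt} to get
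\[ |\theta(t,x)-\theta(t',x)|\lesssim M\big(r^{1/3}+r^{-2}|t-t'|\big). \]
If $d(x)\le r$, the same bound holds because $\theta$ vanishes on $\del\Omega$. Choose $r=|t-t'|^{3/7}$.
\end{proof}

\section{Littlewood--Paley Theory}\label{sec:LP}

From now on $\del\Omega$ is at least $C^{1,\beta}$. This section provides an embedding, a commutator formula and a damping estimate.

The symbols $K_\tau$ and $K'_\tau$ stand for any of the operators $(\tau\Delta)^jP_\tau$ with $j\ge0$. Apply the boundary gradient estimate for $\Delta$ \cite[Section 8.11]{GT} at scale $\min(\sqrt\tau,1)$. With \eqref{eq:gauss}, it gives
\begin{equation}\label{eq:gradgauss}
|\grad_xK_\tau(x,y)|+|\grad_yK_\tau(x,y)|\lesssim\tau^{-1/2}g_\tau(x-y).
\end{equation}
Define $K_\tau\div V(x)=-\int\grad_yK_\tau(x,y)\cdot V(y)\,dy$. For $0<a\le1$ we have
\begin{equation}\label{eq:div}
\norm{K_\tau\div V}_\infty\lesssim\tau^{(a-2)/2}\norm{d^{1-a}V}_\infty,\qquad\norm{K_\tau\div V}_\infty\lesssim\tau^{(a-1)/2}[V]_a.
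\end{equation}
The first bound uses $\int g_\tau(x-y)d(y)^{a-1}dy\lesssim\tau^{(a-1)/2}$. The second uses $\int\grad_yK_\tau(x,y)\,dy=0$, which holds because the kernel vanishes on $\del\Omega$.

Our Littlewood--Paley blocks are $Q_\tau=(\tau\Delta)^2P_\tau$. They satisfy
\begin{equation}\label{eq:Q}
f=\int_0^\infty Q_\tau f\,\frac{d\tau}\tau,\qquad P_\nu Q_\tau=\Big(\frac\tau{\tau+\nu}\Big)^2Q_{\tau+\nu}.
\end{equation}
For $0<s<4$ let $B^s$ be the space of bounded functions with
\[ \norm f_{B^s}:=\sup_{\tau>0}\tau^{-s/2}\norm{Q_\tau f}_\infty<\infty. \]
Since $Q_\tau$ decays exponentially for large $\tau$, these spaces decrease as $s$ increases. Their elements are continuous on $\bar\Omega$ and vanish on $\del\Omega$.

\begin{lemma}\label{lem:besov}
Let $0<s<4$.
\begin{enumerate}[(a)]
\item If $i\in\{0,1\}$ and $i+2j>s$, then $\norm{\grad^i\Delta^jP_\tau f}_\infty\lesssim\tau^{(s-i-2j)/2}\norm f_{B^s}$.
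\item The operators $K_\tau$ are uniformly bounded on $B^s$. The maps $\Lambda^{-1}:B^s\to B^{s+1}$ for $s<3$, $\Delta:B^s\to B^{s-2}$ for $s>2$, and $\Lambda:B^s\to B^{s-1}$ for $1<s<3$ are bounded.
\item If $\del\Omega$ is $C^{k,\beta}$ with $k\le3$, and $s\le k+\beta$ is not an integer, then $B^s$ embeds in $C^s(\bar\Omega)$.
\item If $\del\Omega$ is $C^{3,\beta}$ and $f\in B^3$, then $D^2f$ is log-Lipschitz on $\bar\Omega$, with constant $\lesssim\norm f_{B^3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize the norm of $f$ to be $1$. Since $Q_\nu=4P_{\nu/2}Q_{\nu/2}$, the kernel bounds give
\begin{equation}\label{eq:block}
\norm{\grad^i\Delta^jP_\tau Q_\nu f}_\infty\lesssim\max(\tau,\nu)^{-(i+2j)/2}\nu^{s/2}\qquad(\tau\ge0).
\end{equation}
Integrating against $d\nu/\nu$ proves (a). In (b), the claim for $K_\tau$ follows from \eqref{eq:gauss}, and the claim for $\Delta$ from \eqref{eq:block}. The claim for $\Lambda^{-1}$ follows from
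\begin{equation}\label{eq:Qinv}
Q_\tau\Lambda^{-1}=\frac1{\sqrt\pi}\int_0^\infty\Big(\frac\tau{\tau+\nu}\Big)^2Q_{\tau+\nu}\,\frac{d\nu}{\nu^{1/2}},
\end{equation}
and $\Lambda=-\Delta\Lambda^{-1}$.

For (c) with $s<1$, estimate $f(x)-f(y)$ by splitting the integral in \eqref{eq:Q} at $\tau=|x-y|^2$ and using \eqref{eq:block}.

Let $1<s<2$. The boundary is $C^{1,s-1}$. By the Kellogg--Warschawski theorem \cite[Theorem 3.6]{Po}, the charts $\Phi$ of Section~\ref{sec:velocity} are local $C^{1,s-1}$ diffeomorphisms up to the boundary. The function $f_\tau=(Q_\tau f)\circ\Phi$ vanishes on the real axis, and $\Delta f_\tau=|\Phi'|^2(\Delta Q_\tau f)\circ\Phi$. By \eqref{eq:block}, for $\tau\le1$,
\[ \norm{f_\tau}_\infty+\tau\norm{\Delta f_\tau}_\infty+\tau^{(s+1)/2}[\Delta f_\tau]_{s-1}\lesssim\tau^{s/2}. \]
Schauder estimates at a flat boundary, at scale $\sqrt\tau$, give $|\grad f_\tau|\lesssim\tau^{(s-1)/2}$ and $|D^2f_\tau|\lesssim\tau^{(s-2)/2}$. For $\tau\ge1$ all these quantities decay exponentially. Splitting the integral as before gives $f\circ\Phi\in C^s$, and so $f\in C^s$ near the boundary. In the interior no chart is needed.

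For $s>2$ we have $\Delta f\in B^{s-2}\subseteq C^{s-2}$, and the global Schauder estimates \cite[Chapter 6]{GT} apply.

For (d), let $\tau\le1$. Then $\norm{Q_\tau f}_\infty\lesssim\tau^{3/2}$. We have $\norm{P_\tau g}_{B^s}\lesssim\tau^{-s/2}\norm g_\infty$ by \eqref{eq:gauss}, so (c) gives $\norm{Q_\tau f}_{C^{3,\beta}}\lesssim\tau^{-\beta/2}$. By interpolation, $|D^2Q_\tau f|\lesssim\tau^{1/2}$ and $|D^3Q_\tau f|\lesssim1$. Split the integral once more.
\end{proof}

\begin{lemma}[Commutator formula]\label{lem:comm}
Let $\Psi\in C^1(\bar\Omega)\cap C^2(\Omega)$ vanish on $\del\Omega$, with $|D^2\Psi|=O(d^{a-1})$ for some $a\in(0,1]$. Put
\[ U=\grad^\perp\Psi,\qquad\Sigma=\grad U+(\grad U)^T,\qquad Xf=U\cdot\grad f=\div(Uf). \]
If $g,h\in C^1(\bar\Omega)\cap C^2(\Omega)$ vanish on $\del\Omega$ and have bounded Laplacians, then
\begin{equation}\label{eq:rellich}
\pair{Xg,\Delta h}+\pair{Xh,\Delta g}=-\int\Sigma\grad g\cdot\grad h.
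\end{equation}
For bounded $f$, the commutator $[X,Q_\tau]f$ is a finite linear combination, with universal coefficients, of terms
\begin{equation}\label{eq:comm}
\int_0^\tau K_{\tau-\nu}\div\big(\Sigma\grad K'_\nu f\big)\,d\nu.
\end{equation}
\end{lemma}

\begin{proof}
The field $(Xg)\grad h+(Xh)\grad g-(\grad g\cdot\grad h)U$ is continuous on $\bar\Omega$. Its normal component vanishes on $\del\Omega$, because $U$ is tangential and $g=h=0$ there. Its divergence is the integrable function $Xg\,\Delta h+Xh\,\Delta g+\Sigma\grad g\cdot\grad h$. This proves \eqref{eq:rellich}.

Let $\varphi\in C_c^\infty(\Omega)$. By \eqref{eq:rellich} and the antisymmetry of $X$,
\[ \frac d{d\nu}\pair{XP_\nu f,P_{\tau-\nu}\varphi}=\int\Sigma\grad P_\nu f\cdot\grad P_{\tau-\nu}\varphi. \]
Integrating over $0<\nu<\tau$ gives
\[ [X,P_\tau]f=-\tau\int_0^1P_{(1-\lambda)\tau}\div\big(\Sigma\grad P_{\lambda\tau}f\big)\,d\lambda. \]
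Apply $\tau^2\del_\tau^2$ to both sides. All the resulting integrals converge absolutely, by \eqref{eq:gradgauss} and \eqref{eq:div}.
\end{proof}

\begin{lemma}[Damping]\label{lem:damp}
Let $0<s<4$, and let $f$ be bounded on $[t_1,t_2]\times\Omega$. Suppose that for each $\tau\in(0,1]$ the function $Q_\tau f$ lies in $C^1([t_1,t_2];C(\bar\Omega))$ and solves
\[ (\del_t+U_\tau\cdot\grad+\Lambda)Q_\tau f=R_\tau\qquad\text{in }\Omega, \]
for some vector field $U_\tau$. Put $A(\tau)=\tau^{(1-s)/2}\sup_{t,x}|R_\tau|$. Then
\[ \norm{f(t_2)}_{B^s}\le C_s\sup_{\tau\le1}A(\tau)+C'\norm f_\infty,\qquad\limsup_{\tau\to0}\tau^{-s/2}\norm{Q_\tau f(t_2)}_\infty\le C_s\limsup_{\tau\to0}A(\tau). \]
Here $C_s$ depends only on $s$, and $C'$ only on $s$, $\Omega$ and $t_2-t_1$.
\end{lemma}

\begin{proof}
The function $m_\tau(t)=\norm{Q_\tau f(t)}_\infty$ is Lipschitz. Suppose that $m_\tau(t)>0$ and, after a change of sign, that $Q_\tau f(t,x_0)=m_\tau(t)$. Then $x_0$ is an interior maximum, so the transport term vanishes there. Also $Q_\tau f-P_\nu Q_\tau f\ge0$ at $x_0$ for every $\nu$. For $\nu\ge3\tau$, \eqref{eq:Q} gives $|P_\nu Q_\tau f|\le m_{4\tau}/16$. So by \eqref{eq:subord}, for almost every $t$,
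\[ m_\tau'\le-c_0\tau^{-1/2}\Big(m_\tau-\frac{m_{4\tau}}{16}\Big)+\sup|R_\tau|, \]
where $c_0=2c_*/\sqrt3$. The inequality is trivial at points of differentiability where $m_\tau=0$.

Let $T_j=t_2-(t_2-t_1)2^{-j/2}$ and $a_j=2^{js}\sup_{[T_j,t_2]}m_{4^{-j}}$. Gr\"onwall's inequality, started at time $T_j$, gives
\[ a_{j+1}\le2^{s-4}a_j+c_0^{-1}A(4^{-j-1})+C2^{js}e^{-c(t_2-t_1)2^{j/2}}\norm f_\infty. \]
Since $2^{s-4}<1$, both claims follow along the sequence $\tau=4^{-j}$. For the other $\tau\le1$, use $m_\tau\le16\,m_{\tau'}$ when $\tau'\le\tau\le4\tau'$. For $\tau\ge1$, use \eqref{eq:gauss}.
\end{proof}

\section{Optimal Regularity}\label{sec:reg}

Theorem~\ref{thm:reg} is a consequence of the following bounds.

\begin{proposition}\label{prop:besov}
Let $\del\Omega$ be $C^{k,\beta}$ with $k\in\{1,2,3\}$. Every weak solution satisfies
\[ \norm{\theta(t)}_{B^{\min(k+\beta,3)}}\lesssim M\qquad\text{for }t\ge S. \]
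\end{proposition}

\begin{proof}
By Theorem~\ref{thm:lip}, $\theta$ is uniformly continuous for $t\ge S$, so $\del_t\theta$ is continuous with values in $H^{-1}$. Hence $Q_\tau\theta$ is $C^1$ in time with values in $C(\bar\Omega)$. For any field $U$ as in Lemma~\ref{lem:comm},
\begin{equation}\label{eq:blockeq}
(\del_t+U\cdot\grad+\Lambda)Q_\tau\theta=R_\tau:=[X,Q_\tau]\theta-Q_\tau\div\big((u-U)\theta\big).
\end{equation}
We apply Lemma~\ref{lem:damp} on the intervals $[t-S/2,t]$, finitely many times. Below $\tau\le1$, and factors of $M$ beyond the first are absorbed into the constants.

\step{1}{Up to $B^{1+\beta}$}
By Theorem~\ref{thm:lip} and Lemma~\ref{lem:holderheat}, $\norm\theta_{B^{1/3}}\lesssim M$. Suppose that $\norm\theta_{B^s}\lesssim M$ for some $s\in(0,2)\setminus\{1\}$. Put $a=\min(s,\beta)$ and $\sigma=\min(s,1)$. Then $\psi$ is bounded in $B^{1+a}$. We take $U=\grad^\perp P_\tau\psi$.

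Lemma~\ref{lem:besov} gives $\norm U_{C^a}\lesssim1$ and $\norm{\grad\Delta P_\nu\psi}_\infty\lesssim\nu^{(a-2)/2}$. Integrating the latter over $0<\nu<\tau$ gives $|u-U|\lesssim\tau^{a/2}$. The interior gradient estimate for $U$ on a ball of radius $\frac12\min(d,\sqrt\tau)$ gives
\[ |\grad U|\lesssim d^{a-1}+\tau^{(a-1)/2}. \]
Lemma~\ref{lem:besov} also gives
\[ \norm{\grad K_\nu\theta}_\infty\lesssim M\nu^{(\sigma-1)/2},\qquad\norm{\theta-P_\tau\theta}_\infty\lesssim M\tau^{\sigma/2}. \]
By \eqref{eq:comm} and the first bound in \eqref{eq:div},
\[ \norm{[X,Q_\tau]\theta}_\infty\lesssim M\int_0^\tau(\tau-\nu)^{(a-2)/2}\nu^{(\sigma-1)/2}\,d\nu\lesssim M\tau^{(a+\sigma-1)/2}. \]
The other term of $R_\tau$ obeys the same bound, since
\[ Q_\tau\div\big((u-U)\theta\big)=Q_\tau\div\big((u-U)(\theta-P_\tau\theta)\big)+Q_\tau\big((u-U)\cdot\grad P_\tau\theta\big). \]
Lemma~\ref{lem:damp} now gives $\norm\theta_{B^{a+\sigma}}\lesssim M$. We iterate, lowering $s$ slightly if it equals $1$. After finitely many steps $s>1$, and one more step gives $\norm\theta_{B^{1+\beta}}\lesssim M$.

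\step{2}{Up to $B^{2+\beta}$, for $k\ge2$}
Now $\psi$ is bounded in $B^{2+\beta}\subseteq C^{2,\beta}$, and we take $U=u$. Lemma~\ref{lem:besov} gives $[\Sigma\grad K'_\nu\theta]_\beta\lesssim M$. By \eqref{eq:comm} and the second bound in \eqref{eq:div},
\[ |R_\tau|\lesssim M\int_0^\tau(\tau-\nu)^{(\beta-1)/2}\,d\nu\lesssim M\tau^{(1+\beta)/2}. \]
Hence $\norm\theta_{B^{2+\beta}}\lesssim M$.

\step{3}{Up to $B^3$, for $k=3$}
Now $\psi$ is bounded in $C^{3,\beta}$, and $\norm{K'_\nu\theta}_{C^{2,\beta}}\lesssim M$. So $[\Sigma\grad K'_\nu\theta]_1\lesssim M$. The same estimate gives $|R_\tau|\lesssim M\tau$, and hence $\norm\theta_{B^3}\lesssim M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
The bounds on $\theta$ follow from Proposition~\ref{prop:besov} and Lemma~\ref{lem:besov}(c),(d). For $k\in\{1,2\}$, Lemma~\ref{lem:besov}(b),(c) also bounds $\psi$ in $C^{k,\beta}$ and $\Lambda\theta$ in $C^{k-1,\beta}$. This gives the bound on $\del_t\theta=-u\cdot\grad\theta-\Lambda\theta$.
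\end{proof}

\section{The Boundary Singularity}\label{sec:sing}

In this last section $\del\Omega$ is $C^{3,\beta}$, and $X$ and $\Sigma$ are formed from $U=u$. Put
\[ \omega=-\Delta\theta,\qquad F=\div(\Sigma\grad\theta)=\Delta u\cdot\grad\theta+2\sum_i\grad^\perp\del_i\psi\cdot\grad\del_i\theta. \]
For $t\ge S$, the functions $\omega$, $\theta$ and $\psi$ are bounded in $B^1$, $C^{2,\beta}$ and $C^{3,\beta}$ respectively. By interpolation, $\theta$ and $\psi$ are continuous in time with values in $C^2$ and $C^3$. So $F$ is jointly continuous, and it is $C^\beta$ in $x$.

We will see that $\omega$ solves a drift-diffusion equation with source $F$. The function $\omega$ vanishes on the boundary, but in general the source does not.

\begin{lemma}\label{lem:trace}
On $\del\Omega$ we have $F=-4\W$.
\end{lemma}

\begin{proof}
The functions $\psi$, $\theta$, $\Delta\psi=-\Lambda\theta$ and $\Delta\theta$ all vanish on $\del\Omega$. In particular $\grad\Delta\psi$ and $\grad\theta$ are both normal, so $\Delta u\cdot\grad\theta=0$ there.

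At a boundary point, let the first axis be the oriented tangent and the second the inward normal. Let $f$ be $\psi$ or $\theta$. Differentiating along $\del\Omega$, and using $f=\Delta f=0$ there, we find
\[ f_{11}=-\kappa\,\del_nf,\qquad f_{22}=\kappa\,\del_nf,\qquad f_{12}=\del_s\del_nf. \]
Therefore $F=2(\psi_{11}-\psi_{22})\theta_{12}-2\psi_{12}(\theta_{11}-\theta_{22})=-4\W$.
\end{proof}

\begin{lemma}\label{lem:leading}
For each $t_0>0$ we have $\omega(t_0)-\Lambda^{-1}F(t_0)=o(d\log(1/d))$, uniformly as $d\to0$.
\end{lemma}

\begin{proof}
Let $h=Q_\tau(x,\cdot)$ be the kernel of $Q_\tau$, and test the equation with $-\Delta h$. By \eqref{eq:rellich}, $\pair{X\theta,\Delta h}=\pair{F,h}+\pair{\omega,Xh}$. We obtain
\[ (\del_t+X+\Lambda)Q_\tau\omega=Q_\tau F+[X,Q_\tau]\omega. \]
Given $\eps>0$, choose $t_1\in(0,t_0)$ and a time-independent $F_0\in C^1(\bar\Omega)$ with $|F-F_0|\le\eps$ on $[t_1,t_0]\times\Omega$. Then $f=\omega-\Lambda^{-1}F_0$ satisfies the equation of Lemma~\ref{lem:damp} with
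\[ R_\tau=Q_\tau(F-F_0)+[X,Q_\tau]\omega-XQ_\tau\Lambda^{-1}F_0. \]
The first term is $O(\eps)$. Since $\Sigma$ is bounded, \eqref{eq:comm} gives
\[ \norm{[X,Q_\tau]g}_\infty\lesssim\min\big(\norm g_\infty,\ \tau^{1/4}\norm g_{B^{1/2}}\big). \]
So the second term tends to $0$ with $\tau$. The same bound shows that $XQ_\nu F_0=[X,Q_\nu]F_0+Q_\nu(u\cdot\grad F_0)$ is bounded uniformly in $\nu>0$. By \eqref{eq:Qinv}, the third term is $O(\sqrt\tau)$, with a constant depending on $F_0$.

Lemma~\ref{lem:damp} with $s=1$ gives $\limsup_{\tau\to0}\tau^{-1/2}\norm{Q_\tau f(t_0)}_\infty\lesssim\eps$. By \eqref{eq:Qinv}, we also have $\norm{Q_\tau\Lambda^{-1}(F(t_0)-F_0)}_\infty\lesssim\eps\sqrt\tau$. The implied constants do not depend on $\eps$. Thus $g=\omega(t_0)-\Lambda^{-1}F(t_0)$ satisfies $\norm{Q_\tau g}_\infty=o(\sqrt\tau)$, and hence $\norm{\grad Q_\tau g}_\infty=o(1)$, as $\tau\to0$. Since $Q_\tau g$ vanishes on $\del\Omega$,
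\[ |g(x)|\lesssim\int_0^{d^2}\sqrt\tau\,\frac{d\tau}\tau+d\int_{d^2}^\infty\norm{\grad Q_\tau g}_\infty\frac{d\tau}\tau=o\Big(d\log\frac1d\Big).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
\step{1}{The expansion}
By Lemmas~\ref{lem:leading} and \ref{lem:log}, $\omega=\frac2\pi F(\bar x)\,d\log\frac1d+o(d\log\frac1d)$. With Lemma~\ref{lem:trace}, this is \eqref{eq:expansion}.

If $\W(t,\cdot)\not\equiv0$, then $\Delta\theta(t)$ is not Lipschitz. Moreover, its $L^2$ norm on the curve $\{d=\rho\}$ is at least $c\rho\log(1/\rho)$ for small $\rho$. If $\theta(t)$ were in $H^m$ with $m>7/2$, then $\grad\Delta\theta(t)$ would have uniformly bounded $L^2$ traces on these curves, and that norm would be $O(\rho)$. So $\theta(t)\notin H^m$.

\step{2}{The linear problem}
Choose an arc of $\del\Omega$ on which $\kappa\ne0$. By Hopf's lemma, $\del_n\eta_0>0$. Suppose that every ratio $\del_n\eta_j/\del_n\eta_0$ were constant on this arc. By density, the same would hold for every function in $H^2\cap H_0^1$, which is false. So there are $j\ge1$ and a point $x_*$ of the arc where this ratio has nonzero derivative.

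Let $f=\eta_0+\eta_j$. The quantity $\W$ formed from $e^{-t\Lambda}f$ equals
\[ \kappa\,\big(\lambda_0^{-1/2}-\lambda_j^{-1/2}\big)\,e^{-t(\sqrt{\lambda_0}+\sqrt{\lambda_j})}\,(\del_n\eta_0)^2\,\del_s\frac{\del_n\eta_j}{\del_n\eta_0}. \]
This is nonzero at $x_*$ for every $t$.

\step{3}{Small solutions}
Consider the open set
\[ \mathcal O=\{\eps g:\ 0<\eps<\eps_0,\ \norm{g-f}_2<\eps_0\}. \]
We claim that, for small $\eps_0$, every weak solution with datum in $\mathcal O$ has $\W(t,x_*)\ne0$ on $[S,T]$. If not, there are $\eps_i\to0$, $g_i\to f$, times $t_i\to t_*\in[S,T]$, and weak solutions $\theta_i$ with data $\eps_ig_i$ whose $\W$ vanishes at $(t_i,x_*)$.

For $t>0$ we may test the equation with an eigenfunction $\eta_l\in C^1(\bar\Omega)$. This gives
\[ \Big|\frac d{dt}\pair{\theta_i,\eta_l}+\sqrt{\lambda_l}\pair{\theta_i,\eta_l}\Big|\le\norm{\grad\eta_l}_\infty\,\eps_i^2\norm{g_i}_2^2. \]
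Hence $\theta_i(t_i)/\eps_i\to e^{-t_*\Lambda}f$ weakly in $L^2$. By Proposition~\ref{prop:besov} and Lemma~\ref{lem:besov}, these functions and their images under $\Lambda^{-1}$ are bounded in $C^{2,\beta}(\bar\Omega)$. So both sequences converge in $C^2(\bar\Omega)$. Since $\W$ is quadratic and continuous in this norm, we contradict Step 2.

Finally, $C_c^\infty(\Omega)$ is dense in $L^2$, so $\mathcal O$ contains $\eps g$ for some fixed $g\in C_c^\infty(\Omega)$ and all small $\eps$.
\end{proof}

\appendix
\section{Technical Lemmas}\label{sec:tech}

\begin{lemma}\label{lem:conformal}
Let $\Phi$ be a conformal map on $\Hp$ with $|\arg\Phi'|<\mu\pi/2$, where $0<\mu<1$. Then $z_2^\mu\lesssim|\Phi'(z)|\lesssim z_2^{-\mu}$ on bounded sets. For $z\in\Hp$ and $R\ge z_2$,
\[ \int_{\Hp\cap B(z,R)}|\Phi'|^2\lesssim z_2^2|\Phi'(z)|^2(R/z_2)^{2+2\mu}. \]
\end{lemma}

\begin{proof}
The function $(\Phi')^{1/\mu}$ has positive real part. By the Schwarz--Pick lemma,
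\[ |\Phi'(\zeta)|\le|\Phi'(z)|\left(\frac{|\zeta-\bar z|^2}{z_2\zeta_2}\right)^\mu\qquad\forall z,\zeta\in\Hp. \]
Taking one of the two points to be $i$ proves the first claim.

Join $z$ to any point of $\Hp\cap B(z,R)$ by two vertical segments and a horizontal segment at height $2R$. Since $\mu<1$, the image of this path has length
\[ \lesssim|\Phi'(z)|\int_0^{2R}\Big(\frac{R^2}{z_2y}\Big)^\mu dy\lesssim|\Phi'(z)|\,R\,(R/z_2)^\mu. \]
This bounds the diameter of $\Phi(\Hp\cap B(z,R))$. The integral in the lemma is the area of that set.
\end{proof}

The next lemma adds a source term to known estimates. Let $V$ be a divergence-free field on $\R^2$, continuous in time and smooth in space with bounded derivatives. Let $\mathcal U(s,s')$ be the propagator of $\del_s+V\cdot\grad+|D|$. It is a contraction on $L^1$ and on $L^\infty$. For $0<s-s'\le1$ we use three facts.
\begin{enumerate}[(i)]
\item $\norm{\mathcal Ug}_\infty\le C(s-s')^{-2/q}\norm g_q$ for $q\ge2$, with $C$ universal. This is \cite[Theorem 1]{CV} and interpolation.
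\item If $\norm{V(s)}_{\BMO}\le A$, then $[\mathcal Ug]_\alpha\le C(s-s')^{-\alpha}\norm g_\infty$, where $\alpha\in(0,1/2]$ and $C$ depend only on $A$. This is \cite[Theorem 2]{CV} and scaling.
\item If $[V(s)]_\sigma\le A$ with $\sigma\in(0,1)$, the same bound holds for every $\alpha\le1$, with $C=C(A,\sigma)$. This is \cite[Theorem 1.1]{Si}, scaling and interpolation.
\end{enumerate}
In (ii) and (iii) the local mean of $V$ plays no role, since a moving frame removes it without changing spatial seminorms.

\begin{lemma}\label{lem:plane}
Let $\Theta$ and $V$ be weakly continuous in $s\in[-1,0]$ and lie in $L^2(-1,0;H^{1/2}_{\rm loc}(\R^2))$. Suppose that $\Theta$ is bounded, that $\div V=0$, that $\norm{V(s)}_{\BMO}+\norm{V(s)}_{L^1(B_1)}\le A$, and that
\[ \del_s\Theta+\div(V\Theta)+|D|\Theta=f\qquad\text{in }(-1,0)\times B_1. \]
Then there are $\alpha>0$ and $C$, depending only on $A$, such that
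\[ [\Theta(0)]_{\alpha;B_{1/2}}\le C(\norm\Theta_\infty+\norm f_\infty). \]
If also $[V(s)]_\sigma\le A$ with $\sigma\in(0,1)$, this holds for every $\alpha<1$, with $C=C(A,\sigma,\alpha)$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. On all of $\R^2$, the function $\vartheta=\chi\Theta$ solves the same equation with source
\[ f_1=\chi f+\Theta\,V\cdot\grad\chi+[|D|,\chi]\Theta. \]
Choose $q\in[2,\infty)$ with $\alpha+2/q<1$. Then $\norm{f_1(s)}_q\lesssim\norm\Theta_\infty+\norm f_\infty$. For the second term this is the John--Nirenberg inequality. For the third, apply Calder\'on's theorem that $[|D|,\chi]$ is bounded on $L^q$ \cite{Ca} to $\Theta\mathbf 1_{B_2}$, and estimate the remainder directly from the kernel.

Mollify in $x$. Then
\[ \del_s\vartheta_\eps+V_\eps\cdot\grad\vartheta_\eps+|D|\vartheta_\eps=(f_1)_\eps+r_\eps, \]
where $r_\eps$ is the sum of $(V_\eps-V)\cdot\grad\vartheta_\eps$ and a commutator of the form \eqref{eq:DL}. Both tend to $0$ in $L^1_{s,y}$, by the $H^{1/2}$ regularity of $V$ and $\vartheta$.

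Apply Duhamel's formula on $[-1,0]$ with the drift $V_\eps$. The contribution of $r_\eps$ tends to $0$ in $L^1$. By (i)--(iii), the other two terms have $C^\alpha$ seminorm
\[ \lesssim\norm\Theta_\infty+\int_{-1}^0|s|^{-\alpha-2/q}\norm{f_1(s)}_q\,ds, \]
uniformly in $\eps$. Let $\eps\to0$.
\end{proof}

\begin{lemma}\label{lem:log}
Let $\del\Omega$ be $C^{2,\beta}$ and $F\in C^\beta(\bar\Omega)$. Then, uniformly as $d=d(x)\to0$,
\[ \Lambda^{-1}F(x)=\frac2\pi F(\bar x)\,d\log\frac1d+O(d). \]
\end{lemma}

\begin{proof}
For $\tau\le d^2$ we have $|P_\tau(F-F(\bar x))(x)|\lesssim d^\beta$. For $\tau>d^2$, integrating \eqref{eq:gradgauss} along the segment from $\bar x$ to $x$ gives the bound $Cd\,\tau^{(\beta-1)/2}e^{-c\tau}$. By \eqref{eq:subord}, $\Lambda^{-1}(F-F(\bar x))(x)=O(d)$. So it suffices to treat $F=1$.

Let $\varrho\in C^2(\bar\Omega)$ be positive in $\Omega$ and equal to $d$ near $\del\Omega$. The function $v=\erf(\varrho/(2\sqrt\tau))$ has the same initial and boundary values as $P_\tau1$. It satisfies $|(\del_\tau-\Delta)v|\lesssim\tau^{-1/2}$ for $\tau\le1$. By Duhamel's formula and \eqref{eq:gradgauss},
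\[ |\grad(v-P_\tau1)|\lesssim\int_0^\tau(\tau-\nu)^{-1/2}\nu^{-1/2}\,d\nu\lesssim1. \]
Hence $P_\tau1=v+O(d)$ for $\tau\le1$, while $P_\tau1=O(d\,e^{-c\tau})$ for $\tau\ge1$. Since $\erf(y)=2y/\sqrt\pi+O(y^3)$,
\[ \Lambda^{-1}1=\frac1{\sqrt\pi}\int_0^1\erf\Big(\frac d{2\sqrt\tau}\Big)\frac{d\tau}{\sqrt\tau}+O(d)=\frac d\pi\int_{d^2}^1\frac{d\tau}\tau+O(d)=\frac2\pi\,d\log\frac1d+O(d).\qedhere \]
\end{proof}

\end{document}
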